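\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{main}{Theorem}
\renewcommand{\themain}{\Alph{main}}
\newenvironment{proof}{\medskip\noindent{\bf Proof.}}{\hfill\rule{.5em}{1em}\bigskip}
\newcommand{\CP}{\mathbb{CP}_2}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathcal{D}}

\title{Volume Ratios and Twisted 1-Forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The {\em volume ratio} of a compact $4$-manifold with Ricci curvature at least $3$ is its volume divided by that of the unit sphere. We show that this ratio is at most $3/4$ whenever the intersection form is definite and non-trivial, with equality only for the Fubini-Study metric. This gives the best constant in the volume sphere theorem for definite $4$-manifolds. For asymptotically conical definite manifolds of non-negative Ricci curvature, the best constant is shown to be $1/2$. Following Gursky and LeBrun, we control a perturbed Laplacian by means of a twisted Dirac operator. Our operator acts on $1$-forms, and the resulting estimates do not deteriorate as the second Betti number grows.
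\end{abstract}

\section{Introduction}

A lower bound on the Ricci curvature $r$ singles out a numerical invariant of a complete connected Riemannian $4$-manifold $(M,g)$. If $r\geq 3g$, so that $M$ is compact, set
$$\theta=\frac{{\rm Vol}(M,g)}{{\rm Vol}(S^4)}=\frac{3\,{\rm Vol}(M,g)}{8\pi^2}.$$
If $M$ is non-compact and $r\geq 0$, set
$$\theta=\lim_{R\to\infty}\frac{{\rm Vol}\,B_R(p)}{\pi^2R^4/2}.$$
In either case we call $\theta$ the {\em volume ratio}. The Bishop-Gromov inequality says that $\theta\leq 1$, with equality only for $S^4$ and $\R^4$.

Perelman \cite{per1} proved that $M$ is homeomorphic to a sphere, or respectively contractible, when $\theta$ is close enough to $1$. Cheeger and Colding \cite{cc} then identified the diffeomorphism type. But how close is close enough? The fundamental group is trivial as soon as $\theta>1/2$, by Bishop's inequality in the compact case and by \cite{and,li} in the other. For the higher homotopy groups, the explicit constants extracted from Perelman's argument \cite{munn} are extremely close to $1$. The standard examples are far from this range. The Fubini-Study metric on $\CP$ has $\theta=3/4$, and the Eguchi-Hanson metric \cite{eh} has $\theta=1/2$.

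Sharper statements have required additional structure. The optimal volume bound for K\"ahler metrics is due to Zhang \cite{zhang}, and there are pinching theorems for $\CP$ which assume control of the Weyl tensor \cite{cgz,lai}. The work closest to ours concerns definite intersection forms. Gursky and LeBrun \cite{gl}, extending \cite{leb}, used spin$^c$ Dirac operators to bound the Yamabe invariant of a $4$-manifold with non-trivial definite form by $4\pi\sqrt{2b_2+16}$. Together with a Sobolev inequality of Ilias \cite{ilias}, this gives
$$\theta\leq \frac{b_2+8}{12}.$$
The bound is sharp for $\CP$, as Petean \cite{pet} observed. However, it gets worse with each new homology class, and says nothing once $b_2\geq 4$. The reason is that the Chern class of a spin$^c$ structure must be characteristic, so that every class contributes to the curvature of the twisting bundle.

In this article we keep the strategy of \cite{gl}, but replace spinors by $1$-forms. The Weitzenb\"ock formula then involves the Ricci tensor, and in exchange the line bundle may be chosen freely. Let us call an oriented $4$-manifold {\em definite} if the intersection form on its compactly supported cohomology does not take both signs. The zero form is allowed.

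\begin{main}
Let $(M,g)$ be a compact definite $4$-manifold with $r\geq 3g$. If $b_2(M)\neq 0$, then $\theta\leq 3/4$, with equality iff $(M,g)$ is isometric to $\CP$ with the Fubini-Study metric. If $b_2(M)\geq 2$, then $\theta\leq 2/3$. In particular, $M$ is homeomorphic to $S^4$ if $\theta>3/4$, and to $S^4$ or $\CP$ if $\theta>2/3$.
\end{main}

Perelman \cite{per2} also constructed metrics of positive Ricci curvature on connected sums of arbitrarily many copies of $\CP$, with diameter bounded above and volume bounded below. Our next result limits the volume ratio of any such family.

\begin{main}
For every $\theta_0>1/3$ there is a number $N(\theta_0)$ such that every compact definite $4$-manifold with $r\geq 3g$ and $\theta\geq\theta_0$ has $b_2\leq N(\theta_0)$.
\end{main}

The same operator can be used on open manifolds. We say that $(X,g)$ is {\em asymptotically conical} if the complement of some compact set is diffeomorphic to $(1,\infty)\times \Sigma$, with $\Sigma$ compact, in such a way that the rescalings $R^{-2}g$ converge in $C^2$ on annuli to a cone metric $dt^2+t^2h$.

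\begin{main}
Let $(X,g)$ be a complete, asymptotically conical, definite $4$-manifold with $r\geq 0$. If $\theta>1/2$, then $X$ is homeomorphic to $\R^4$. The Eguchi-Hanson metric shows that $1/2$ cannot be replaced by a smaller number.
\end{main}

Thus the best constants are $3/4$ and $1/2$ for the manifolds considered here. We do not settle the question for indefinite intersection forms, since each class of the opposite sign lowers the index of our operator by one. Nor do we remove the asymptotic hypothesis from Theorem C, or claim that the constants $2/3$ and $1/3$ are optimal.

\section{Sobolev Inequalities}

From now on, $(M,g)$ is complete, connected and oriented, and $r\geq\lambda g$. Either $M$ is compact and $\lambda=3$, or else $M$ is non-compact, $\lambda=0$ and $\theta>0$. We write $\Delta=d^*d$ and $\|\cdot\|_p$ for the $L^p$ norm. For a function, or a section of a vector bundle with metric connection, set
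$$\|\xi\|_*^2=\int_M\left(6|\nabla\xi|^2+4\lambda|\xi|^2\right)d\mu .$$
On functions, this is the quadratic form of the Yamabe Laplacian $6\Delta+s$, with the scalar curvature $s$ replaced by its lower bound $4\lambda$. It will be convenient to put
$$c=8\sqrt2\,\pi .$$

The compact case of the following inequality is due to Ilias \cite{ilias}. The non-compact case is due to Balogh and Krist\'aly \cite{bk}; see also Brendle \cite{bre}.

\begin{thm}\label{sob}
Every compactly supported $u\in L^2_1(M)$ satisfies
$$\|u\|_*^2\geq c\sqrt{3\theta}\,\|u\|_4^2 .$$
\end{thm}

By Kato's inequality, the same is true for sections. The Cauchy-Schwarz inequality now tells us which perturbations of $6\Delta+4\lambda$ remain positive.

\begin{cor}\label{pert}
For all $f\in L^2(M)$ and all compactly supported $u\in L^2_1(M)$,
$$c\int_M|f|\,u^2\,d\mu\leq\frac{\|f\|_2}{\sqrt{3\theta}}\,\|u\|_*^2 .$$
\end{cor}

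We will also need a version of the Cwikel-Lieb-Rozenblum inequality. The proof given here is Rumin's \cite{rum}.

\begin{lem}\label{clr}
Suppose that $M$ is compact and $\theta\geq 1/3$. Let $E$ be a vector bundle of rank at most $4$ with a metric connection, and let $f\geq 0$ satisfy $\|f\|_2\leq 1$. Then the quadratic form $\int f|\xi|^2d\mu$ on $L^2_1(E)$ has at most $C\delta^{-2}$ eigenvalues larger than $\delta$, relative to $\|\xi\|_*^2$. Here $C$ is an absolute constant.
\end{lem}
\begin{proof}
The form is compact, by Rellich's lemma and approximation of $f$ by bounded functions. Theorem \ref{sob} implies that the heat kernel of $6\Delta+12$ is at most an absolute constant times $t^{-2}$ \cite[\S 2.4]{dav}. By semigroup domination \cite{hsu}, the same holds for the operator $6\nabla^*\nabla+12$ on $E$. Let $\phi_l$ be an $L^2$-orthonormal basis of eigensections of this operator, with eigenvalues $\nu_l$. Taking $t=1/\tau$ bounds $\sum_{\nu_l\leq\tau}|\phi_l|^2$ by a constant times $\tau^2$. Summing over dyadic intervals, we obtain the pointwise bound
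$$\sum_{\nu_l\leq\tau}\nu_l^{-1}|\phi_l|^2\leq C_1\tau .$$

Let $\Pi_\tau$ be the projection onto the span of these $\phi_l$. Suppose that $\xi_1,\ldots,\xi_n$ are orthonormal for $\|\cdot\|_*$, and set $\rho=(\sum|\xi_i|^2)^{1/2}$. Bessel's inequality gives $\sum_i|\Pi_\tau\xi_i|^2\leq C_1\tau$ at every point. Hence
\begin{align*}
n=\int_0^\infty\sum_i\|\xi_i-\Pi_\tau\xi_i\|_2^2\,d\tau
&\geq\int_M\int_0^\infty\left(\rho-\sqrt{C_1\tau}\right)_+^2d\tau\,d\mu\\
&=\frac1{6C_1}\int_M\rho^4\,d\mu .
\end{align*}
If the $\xi_i$ are eigenvectors of our form with eigenvalues larger than $\delta$, then $n\delta\leq\int f\rho^2d\mu\leq\sqrt{6C_1n}$. Thus $n\leq 6C_1\delta^{-2}$.
\end{proof}

\begin{cor}\label{cover}
In the situation of Lemma \ref{clr}, the ball $\{\|\xi\|_*\leq K\}$ can be covered by sets of diameter at most $\delta$ for the seminorm $(\int f|\xi|^2d\mu)^{1/2}$. The number of sets needed depends only on $K$ and $\delta$.
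\end{cor}
\begin{proof}
The seminorm is bounded by $\|\cdot\|_*$. By the lemma, it is bounded by $(\delta/4K)\|\cdot\|_*$ on the orthogonal complement of a subspace of controlled dimension. Now cover the ball of radius $K$ in that subspace by sets of diameter $\delta/2$.
\end{proof}

\section{Twisted 1-Forms}

Let $L\to M$ be a Hermitian line bundle, and let $A$ be a unitary connection on $L$ with curvature $F=-2\pi i\varphi$. The real closed $2$-form $\varphi$ then represents $x=c_1(L)$. Norms of $2$-forms are defined by $|\varphi|^2d\mu=\varphi\wedge\star\varphi$, and superscripts $\pm$ denote self-dual and anti-self-dual parts. Consider the elliptic operator
$$\D=(d_A^*,\sqrt2\,d_A^-):\Gamma(\Lambda^1\otimes L)\to\Gamma\left((\Lambda^0\oplus\Lambda^-)\otimes L\right).$$
It is part of the deformation operator \cite{ahs} of the reducible connection on $\R\oplus L$, and as such is familiar from the work of Fintushel and Stern \cite{fs}.

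Locally, $\D$ is the Dirac operator on $\mathbb{S}_+$ twisted by $\mathbb{S}_-\otimes L$. Globally, it makes sense for {\em every} $L$, whether or not $M$ is spin. If $M$ is compact and $L$ is trivial, Hodge theory shows that its index is $b_1-1-b^-$. Since $\mathbb{S}_-$ has rank $2$, the index theorem gives in general
\begin{equation}\label{ind}
{\rm ind}\,\D=x^2-(1-b_1+b^-).
\end{equation}

The Weitzenb\"ock formula for $\D$ (cf.\ \cite{bl}) reads
\begin{equation}\label{weitz}
\D^*\D a=\nabla^*\nabla a+r(a)+2F^+\cdot a ,
\end{equation}
where $F^+\cdot a=\sum_jF^+(e_j,\,\cdot\,)\,a(e_j)$ in an orthonormal frame. Viewed as a skew endomorphism of $\Lambda^1$, the form $\varphi^+$ has square $-|\varphi^+|^2/2$. We may therefore write
$$-2\langle F^+\cdot a,a\rangle=2\sqrt2\,\pi\,\langle\varphi,q(a)\rangle ,$$
where $q:\Lambda^1\otimes L\to\Lambda^+$ is a parallel quadratic map with $|q(a)|\leq|a|^2$.

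The exponent in the next lemma comes from the refined Kato inequality, as in Hijazi's eigenvalue estimate \cite{hij,cgh}.

\begin{lem}\label{kato}
Suppose that $\D a=0$ on an open set. Put $u=|a|^{2/3}$ and $\xi=|a|^{-4/3}q(a)$, with $\xi=0$ where $a=0$. Then $|\xi|\leq u$, the function $u$ is locally in $L^2_1$, and
\begin{equation}\label{sub}
6\Delta u+4\lambda u\leq c\,\langle\varphi,\xi\rangle
\end{equation}
in the weak sense. If $M$ is compact and $\D a=0$ on all of $M$, then also
\begin{equation}\label{grad}
\int_M|\nabla\xi|^2d\mu\leq C\int_M|\varphi^+|\,u^2\,d\mu
\end{equation}
for an absolute constant $C$.
\end{lem}
\begin{proof}
Let $h=(|a|^2+\epsilon^2)^{1/2}$. At a given point, choose the frame so that $\nabla h$ is a multiple of $e_1$. The symbol of $\D$ at a unit covector is an isometry, so $\D a=0$ implies that $|\nabla_1a|\leq\sum_{j>1}|\nabla_ja|$. Hence $|\nabla_1a|^2\leq3\sum_{j>1}|\nabla_ja|^2$, and
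\begin{equation}\label{ref}
|\nabla h|^2\leq|\nabla_1a|^2\leq\tfrac34|\nabla a|^2 .
\end{equation}
On the other hand, (\ref{weitz}) gives
\begin{equation}\label{boch}
\tfrac12\Delta h^2+|\nabla a|^2+\lambda|a|^2\leq2\sqrt2\,\pi\,\langle\varphi,q(a)\rangle .
\end{equation}
Since $6\Delta h^{2/3}=4h^{-4/3}\left(\frac12\Delta h^2+\frac43|\nabla h|^2\right)$, we conclude that
$$6\Delta h^{2/3}+4\lambda h^{-4/3}|a|^2\leq c\,h^{-4/3}\langle\varphi,q(a)\rangle .$$
Multiplying by $h^{2/3}$ times the square of a cut-off function shows that $h^{2/3}$ is locally bounded in $L^2_1$, uniformly in $\epsilon$. As $\epsilon\to0$, the terms without derivatives converge uniformly on compact sets, and (\ref{sub}) follows.

If $M$ is compact, multiply (\ref{boch}) by $h^{-2/3}$ and integrate. This yields
$$\int_Mh^{-2/3}\left(|\nabla a|^2-\tfrac23|\nabla h|^2\right)d\mu\leq2\sqrt2\,\pi\int_M|\varphi^+|\,u^2\,d\mu .$$
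By (\ref{ref}), the left side is at least $\frac12\int h^{-2/3}|\nabla a|^2d\mu$. The gradient of $h^{-4/3}q(a)$ is bounded by a constant times $h^{-1/3}|\nabla a|$, so letting $\epsilon\to0$ proves (\ref{grad}).
\end{proof}

When $M$ is compact, let $x^+$ denote the class of the self-dual part of the harmonic representative of $x$. A positive index now forces an upper bound on the volume.

\begin{thm}\label{closed}
Let $(M,g)$ be a compact oriented $4$-manifold with $r\geq3g$, and let $x\in H^2(M,\mathbb{Z})$ satisfy $x^2>1+b^-(M)$. Then
$$\theta\leq\frac{(x^+)^2}{3}.$$
\end{thm}
\begin{proof}
Choose $L$ with $c_1(L)=x$, and choose $A$ so that $\varphi$ is harmonic. Then $\|\varphi^+\|_2^2=(x^+)^2$. By (\ref{ind}), there is a solution $a\not\equiv0$ of $\D a=0$. Testing (\ref{sub}) against $u$ and applying Corollary \ref{pert}, we find that
$$\|u\|_*^2\leq c\int_M|\varphi^+|\,u^2\,d\mu\leq\frac{\|\varphi^+\|_2}{\sqrt{3\theta}}\,\|u\|_*^2 .$$
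Since $u\not\equiv0$, the claim follows.
\end{proof}

\section{Large Betti Numbers}

Suppose that $M$ is compact, with positive-definite intersection form. By Donaldson's theorem \cite{don}, which holds for any fundamental group, there are integral classes $x_1,\ldots,x_{b_2}$ with $x_i\cdot x_j=\delta_{ij}$. Their harmonic representatives $\omega_i$ are self-dual, and so are orthonormal in $L^2$. Each class $x_1+x_j$ with $j\geq2$ has square $2$, and therefore gives an operator of index at least $1$. We will show that, if $b_2$ is large, then $j$ can be chosen so that $\omega_1$ and $\omega_j$ hardly interact. The estimate then behaves as though only one of them were present.

\begin{thm}\label{many}
Let $\theta_0>1/3$. If $(M,g)$ is compact, with positive-definite intersection form, $r\geq3g$ and $\theta\geq\theta_0$, then $b_2(M)$ is bounded by a number depending only on $\theta_0$.
\end{thm}
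\begin{proof}
Set $\kappa=(3\theta_0)^{-1/2}<1$, and fix $\epsilon>0$ with $\kappa+3c\epsilon<1$. We may assume that $b_2\geq2$. Note that $\|\cdot\|_4\leq\|\cdot\|_*$, by Theorem \ref{sob}.

For each $j\geq2$, apply Lemma \ref{kato} to a non-zero solution of $\D a=0$ with $\varphi=\omega_1+\omega_j$, scaled so that $\|u\|_*=1$. By (\ref{sub}) and (\ref{grad}), we obtain a pair $(u,\xi)$ with
\begin{equation}\label{adm}
|\xi|\leq u,\qquad\|u\|_*=1,\qquad\|\xi\|_*\leq K,
\end{equation}
where $K$ is an absolute constant, and
\begin{equation}\label{one}
1\leq c\int_M\langle\omega_1+\omega_j,u\xi\rangle\,d\mu .
\end{equation}

Let $U\subset L^2_1(M)$ be spanned by the eigenfunctions of the form $\int|\omega_1|u^2d\mu$, relative to $\|u\|_*^2$, whose eigenvalues exceed $\epsilon$. By Lemma \ref{clr}, the dimension of $U$ is bounded in terms of $\epsilon$. Write $u=v+w$, where $v\in U$ and $w\perp U$. This splitting is orthogonal for both forms. Thus $\|v\|_*^2+\|w\|_*^2=1$, and Corollary \ref{pert} gives
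\begin{equation}\label{first}
c\int_M\langle\omega_1,u\xi\rangle\,d\mu\leq c\int_M|\omega_1|\,u^2\,d\mu\leq\kappa\|v\|_*^2+c\epsilon .
\end{equation}

To handle $\omega_j$, define
$$T(u,\xi,v)=\frac{\xi}{u}\left(u^2-(u-v)^2\right)_+=v_+\left(2-\frac{v_+}{u}\right)_+\xi ,$$
with $T=0$ where $u=0$. Then
\begin{equation}\label{rem}
|T|\leq u^2,\qquad|u\xi-T|\leq w^2 .
\end{equation}
The function $T$ vanishes unless $0<v<2u$. On the convex cone $|\xi|\leq u$, we therefore have $|\partial_vT|\leq2u$, $|\partial_uT|\leq2|v|$ and $|\partial_\xi T|\leq2|v|$. Hence
\begin{equation}\label{lip}
|T(u,\xi,v)-T(u',\xi',v')|\leq2u\,|v-v'|+2|v'|\left(|u-u'|+|\xi-\xi'|\right).
\end{equation}

Let $\mathcal{T}\subset L^2(\Lambda^+)$ consist of all the $T(u,\xi,v)$ for which $(u,\xi)$ satisfies (\ref{adm}) and $v$ lies in the unit ball of $U$. This set does not depend on $j$, and it is contained in the unit ball of $L^2$. We claim that it is covered by $n$ sets of diameter at most $\epsilon$, where $n$ depends only on $\epsilon$.

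Indeed, choose a $\delta$-net in the unit ball of $U$. Replacing $v$ by the nearest point $v'$ of the net changes $T$ by at most $2\|u\|_4\|v-v'\|_4\leq2\delta$ in $L^2$. For each $v'$, apply Corollary \ref{cover} to the bundle $\R\oplus\Lambda^+$ and the weight $f=(v')^2$. This divides the pairs $(u,\xi)$ into a controlled number of sets. By (\ref{lip}), $T(u,\xi,v')$ varies by at most $4\delta$ on each of them. Taking $\delta=\epsilon/8$ proves the claim.

Choose a point $T_m\in\mathcal{T}$ in each of the covering sets which meets $\mathcal{T}$. By Bessel's inequality, at most $\epsilon^{-2}$ of the $\omega_j$ satisfy $|\langle\omega_j,T_m\rangle_{L^2}|>\epsilon$ for a given $m$. If $b_2>1+n\epsilon^{-2}$, there is consequently some $j\geq2$ such that $|\langle\omega_j,T\rangle_{L^2}|\leq2\epsilon$ for {\em every} $T\in\mathcal{T}$. For the pair $(u,\xi)$ belonging to this $j$, the bound (\ref{rem}) and Corollary \ref{pert} give
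$$c\int_M\langle\omega_j,u\xi\rangle\,d\mu\leq2c\epsilon+c\int_M|\omega_j|\,w^2\,d\mu\leq2c\epsilon+\kappa\|w\|_*^2 .$$
Adding this to (\ref{first}) and using (\ref{one}), we get $1\leq\kappa+3c\epsilon$, contrary to the choice of $\epsilon$. Hence $b_2\leq1+n\epsilon^{-2}$.
\end{proof}

\section{Euclidean Ends}

The term $-1$ in (\ref{ind}) comes from the constant functions. On an open manifold of infinite volume these are not square-integrable, so one expects a single class of square $1$ to suffice. In fact, the required solution of $\D a=0$ can be written down directly.

\begin{thm}\label{open}
Let $M$ be a compact oriented $4$-manifold with non-trivial, positive-definite intersection form, and let $g$ be a complete metric on $X=M-\{p\}$ with $r\geq0$. Suppose that a punctured neighborhood of $p$ can be identified with $\{y\in\R^4:|y|>1\}$ so that $g$ is uniformly equivalent there to the Euclidean metric. Then $\theta\leq1/3$.
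\end{thm}
\begin{proof}
The hypothesis on the end implies that $\theta>0$. Let $\chi_R$ be a cut-off function which equals $1$ inside the annulus $\Omega_R=\{R<|y|<2R\}$ and $0$ outside it, with $d\chi_R$ compactly supported in $\Omega_R$ and $|d\chi_R|\leq C/R$.

We first consider the untwisted operator $\D_0=(d^*,\sqrt2\,d^-)$. Let $\mathcal{W}$ be the completion of the compactly supported real $1$-forms in the norm $\|\nabla b\|_2$. Then $\mathcal{W}\subset L^4$, by Theorem \ref{sob}. Formula (\ref{weitz}) gives $\|\D_0b\|_2\geq\|\nabla b\|_2$, so $\D_0:\mathcal{W}\to L^2$ has closed range. We claim that it is onto.

A pair $(f,\beta)$ orthogonal to the range is smooth and satisfies $df+\sqrt2\,d^*\beta=0$. Thus $f$ is an $L^2$ harmonic function on a complete manifold of infinite volume, and so vanishes. The anti-self-dual form $\beta$ is therefore closed. Since $H^2(\Omega_R)=0$, we may write $\beta=d\alpha$ on $\Omega_R$. By scaling from a fixed Euclidean annulus, $\alpha$ can be chosen so that
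$$\|\alpha\|_{L^2(\Omega_R)}\leq CR\,\|\beta\|_{L^2(\Omega_R)}.$$
The forms $\beta_R=\chi_R\beta+d\chi_R\wedge\alpha$ are then closed and compactly supported, and converge to $\beta$ in $L^2$. Definiteness gives
$$-\|\beta\|_2^2=\lim_{R\to\infty}\int_X\beta_R\wedge\beta_R\geq0,$$
so $\beta=0$, as claimed.

By \cite{don}, there is a line bundle $L\to M$ with $c_1(L)^2=1$. Give it a connection $A_0$ which is trivial near $p$, and let $\phi_0$ be a smooth section which is parallel and of unit length near $p$. The curvature $-2\pi i\varphi_0$ of $A_0$ has compact support in $X$. Choose $b\in\mathcal{W}$ with $d^*b=0$ and $d^-b=-\varphi_0^-$, and set $A=A_0-2\pi ib$. The curvature of $A$ is $-2\pi i\varphi$, where $\varphi=\varphi_0+db$ is self-dual. Approximating $b$ by compactly supported forms, we see that
$$\|\varphi\|_2^2=\int_X\varphi\wedge\varphi=1 .$$

Outside a compact set we have $\D_0b=0$, so $|b|^{2/3}$ is subharmonic there, by Lemma \ref{kato}. Since $b\in L^4$, the mean value inequality shows that $|b|\to0$ at infinity. The Green's function of $X$ is $O(|y|^{-2})$ \cite{ly}, so the maximum principle gives $|b|=O(|y|^{-3})$. In particular, $d_A\phi_0\in L^2$.

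Now let $a$ be the element of least norm in the $L^2$ closure of the set of all $d_A(\phi_0+\psi)$, where $\psi$ has compact support. By Theorem \ref{sob}, $a=d_A\phi$ for some section $\phi$ with $\phi-\phi_0\in L^4$. Minimality means that $d_A^*a=0$, and $d_Aa=-2\pi i\varphi\,\phi$ is self-dual. Thus $\D a=0$. Moreover, $\phi\not\equiv0$ because $\phi_0\notin L^4$. If $a$ vanished identically, $\phi$ would be a non-zero parallel section, which is impossible since $\varphi\not\equiv0$.

Hence $u=|a|^{2/3}$ is a non-zero element of $L^3$ satisfying (\ref{sub}). Testing against $\chi_R^2u$ gives
$$\|\chi_Ru\|_*^2\leq c\int_X|\varphi|\,\chi_R^2u^2\,d\mu+6\int_X|d\chi_R|^2u^2\,d\mu .$$
The last integral is $O(R^{-2/3})$, by H\"older's inequality. Theorem \ref{sob} therefore yields
$$c\left(\sqrt{3\theta}-1\right)\|\chi_Ru\|_4^2\leq O(R^{-2/3}).$$
Letting $R\to\infty$, we conclude that $3\theta\leq1$.
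\end{proof}

\section{The Main Results}

Reversing the orientation if necessary, we may assume that the intersection form of a definite manifold is non-negative. Theorem B is then just Theorem \ref{many}.

For Theorem A, the case $b_2=1$ rests on the following result of Gursky and LeBrun \cite{gl}. Here $Y_\gamma$ is the Yamabe constant of the conformal class $\gamma$.

\begin{thm}[Gursky-LeBrun]\label{glthm}
Let $M$ be a compact oriented $4$-manifold with $b^+=1$ and $b^-=0$. Then $Y_\gamma\leq12\sqrt2\,\pi$ for every $\gamma$, and equality holds only for the Fubini-Study class on $\CP$.
\end{thm}

\noindent{\bf Proof of Theorem A.}
If $b_2\geq2$, Donaldson's theorem supplies a class $x=x_1+x_2$ with $x^2=2$. Since $b^-=0$, we have $x^+=x$, and Theorem \ref{closed} gives $\theta\leq2/3$.

If $b_2=1$, we argue as in \cite{pet}. Let $u>0$ minimize the Yamabe quotient of $g$, with $\|u\|_4=1$. Since $s\geq12$, Theorems \ref{glthm} and \ref{sob} give
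$$12\sqrt2\,\pi\geq Y_{[g]}=\int_M\left(6|\nabla u|^2+su^2\right)d\mu\geq\|u\|_*^2\geq8\sqrt6\,\pi\sqrt\theta ,$$
so $\theta\leq3/4$. If equality holds, then $s\equiv12$ and $[g]$ is the Fubini-Study class. By Obata's theorem \cite{oba}, $g$ is then the Fubini-Study metric. Conversely, that metric has volume $2\pi^2$ when scaled so that $r=3g$, and hence $\theta=3/4$.

Finally, if $\theta>2/3$, Bishop's inequality on the universal cover shows that $M$ is simply connected. We have just seen that $b_2\leq1$, and that $b_2=0$ if $\theta>3/4$. The homeomorphism type is therefore as stated, by Freedman's theorem \cite{free}.
\hfill\rule{.5em}{1em}\bigskip

\noindent{\bf Proof of Theorem C.}
Since $\theta>0$, the splitting theorem shows that $X$ has only one end, so the link $\Sigma$ is connected. The limiting cone has non-negative Ricci curvature. Thus $(\Sigma,h)$ has Ricci curvature at least $2$, and its volume is $\theta\,{\rm Vol}(S^3)$. As $\theta>1/2$, Bishop's inequality implies that $\Sigma$ is simply connected, and so $\Sigma$ is diffeomorphic to $S^3$ by Hamilton's theorem \cite{ham}. The manifold $X$ is also simply connected \cite{and,li}.

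We may therefore write $X=M-\{p\}$, where $M$ is smooth, compact, simply connected and definite. On the end, $g$ is uniformly equivalent to the Euclidean metric. If $b_2(M)$ were non-zero, Theorem \ref{open} would give $\theta\leq1/3$. Hence $M$ is a homotopy sphere, and $X$ is homeomorphic to $\R^4$ by \cite{free}.

The Eguchi-Hanson metric on $T^*S^2$ is Ricci-flat and asymptotic to $\R^4/\pm1$, and its intersection form has rank one. It thus satisfies all the other hypotheses, with $\theta=1/2$.
\hfill\rule{.5em}{1em}

\end{document}
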